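\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathtools,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\V}{\mathcal V}
\newcommand{\X}{\mathcal X}
\newcommand{\nn}{\mathbf n}
\newcommand{\ee}{\mathfrak e}
\newcommand{\ls}{\lesssim_*}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\wn}[1]{\langle#1\rangle}

\title[Jump discontinuity for unforced IPM]{Finite-Time Jump Discontinuity and Velocity Blow-Up for the Unforced Two-Dimensional IPM Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

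\begin{abstract}
We prove that a smooth solution of the unforced IPM equation on $\T^2$ or $\R^2$ can develop a jump discontinuity in finite time. The initial density is smooth and compactly supported. Two particles carrying its maximum and its minimum collide at $t=1$, the density converges smoothly away from the collision point, and the $L^\infty$ norm of the velocity diverges like $\log\frac1{1-t}$. The proof uses a cascade of Saffman--Taylor fingers on a single thin interface.
\end{abstract}

\maketitle

\section{Introduction}

Smooth solutions of the incompressible porous media (IPM) equation
\begin{equation}\label{eq:ipm}
 \partial_t\rho+u\cdot\nabla\rho=0,\qquad u=-\nabla p-\rho e_2,\qquad \operatorname{div}u=0,
\end{equation}
are now known to lose differentiability in finite time for suitable data. C\'ordoba and Mart\'inez-Zoroa \cite{CMZ} proved this on $\R^2$ with a force that is smooth in space. Alp\"oge, Buckmaster, and Coiculescu \cite{ABC} proved it on $\T^2$ with a force that is smooth in space and time. Zheng \cite{Zheng} and Dai \cite{Dai} then removed the force on $\T^2$. All four theorems assert the divergence of first derivatives. In \cite{ABC,Zheng} the density converges in $C^\eta$ for every $\eta<1$, so the density and the velocity are still continuous at the singular time.

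We show that the density itself can become discontinuous and the velocity itself can become unbounded, in two dimensions and without a force. The jump is as large as transport permits: it equals the full oscillation of the initial density. The result holds on the torus and on the plane.

The mechanism differs from that of \cite{CMZ,ABC,Zheng,Dai}, where oscillations of rapidly decreasing amplitude amplify one another. We keep the whole density contrast in one thin layer and let the layer form fingers on the tips of fingers. The new ingredients are the alternation of rising and falling fingers, which thins both sides of the layer faster than the length scale decreases; a stability estimate for very long fingers; and a fixed point argument that turns the resulting singular interface into a smooth density.

Several ideas come from earlier work. The explicit finger solution is that of Saffman \cite{Saffman} and, for two fluids, of Jacquard and S\'eguier \cite{JS}. A one-sided bound on the pressure Hessian is used to solve the linearized equation backward in \cite{Zheng,Dai}, following OpenAI's construction for the Euler equations; Lemma~\ref{lem:linear-ipm} is their estimate. We smooth a remainder to prevent a loss of derivatives and keep the smoothing error as a force, in the spirit of the cutoffs of \cite{ABC}. Constructing a singular solution by integrating away from the singular time and using compactness goes back to Merle \cite{Merle}.

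This paper was written by a language model. It has not been checked in a proof assistant.

\section{Overview}

Let $\D$ be $\T^2=(\R/2\pi\mathbb Z)^2$ or $\R^2$, and write $z=(x,y)=x+iy$. The velocity $u=u[\rho]$ is given by the multiplier $(\xi_1\xi_2,-\xi_1^2)/|\xi|^2$, with zero mean on the torus. We define $\nabla p=-u-\rho e_2$, so that $\Delta p=-\partial_y\rho$. The factor $2\pi$ used in \cite{ABC} can be absorbed into $\rho$.

\begin{theorem}[Finite-time discontinuity]\label{thm:main}
Let $m\geq2$. There are $\varrho>0$ and $\rho_{\rm in}\in C_c^\infty(\D)$, even in $x$ and with $0\leq\rho_{\rm in}\leq\varrho$, such that the solution of \eqref{eq:ipm} with $\rho(0)=\rho_{\rm in}$ is smooth on $[0,1)\times\D$ and has the following properties, for some $C>0$.
\begin{enumerate}
\item Two particle trajectories $X_+$ and $X_-$, carrying the densities $0$ and $\varrho$, converge to the origin as $t\uparrow1$, and
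\[
 |X_+(t)-X_-(t)|\leq C(1-t)^m.
\]
\item The density converges in $C^\infty_{\rm loc}(\D\setminus\{0\})$ to a function $\rho_*$. Near the origin,
\[
 \rho_*=\varrho\quad\text{for }y>C|x|,\qquad \rho_*=0\quad\text{for }y<-C|x|.
\]
\item For $t$ close to one,
\[
 C^{-1}\log\frac1{1-t}\leq\|u(t)\|_{L^\infty}\leq C\log\frac1{1-t}.
\]
\end{enumerate}
\end{theorem}

In particular $\|\nabla\rho(t)\|_{L^\infty}\gtrsim(1-t)^{-m}$. Since $u$ is bounded in $L^2$, also $\|\nabla u(t)\|_{L^\infty}\to\infty$. On the torus, subtracting a constant gives a solution with zero mean. The singular set here is one point, and every $L^p$ norm of $\rho$ is conserved up to and including $t=1$. We do not prove a loss of $L^2$ norm, nor blow-up from analytic data.

\subsection{Strategy}

\paragraph{\textbf{Reversal of time.}}
If $\rho$ solves \eqref{eq:ipm} on $(0,T]$, then
\begin{equation}\label{eq:reversal}
 (x,y,t)\longmapsto T\rho\bigl(x,-y,T(1-t)\bigr)
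\end{equation}
solves it on $[0,1)$. From now on the singular time is therefore $t=0$. We construct a drop of heavy fluid that is smooth for $t>0$ and whose transition layer is pinched, at $t=0$, at one point of its upper side. Near that point heavy fluid lies below light fluid, which is the stable arrangement.

\paragraph{\textbf{Fingers change the thickness of a layer.}}
A thin layer moves like a sharp interface, according to the Muskat equation. The curves $\sinh y=e^{N-t}\cos x$ solve that equation exactly. They describe fingers of length about $N$ that retract in time $N$. Label the densities in the layer by $r\in[-1,1]$. During the retraction, the sublayer $r$ thickens by a factor of about $e^{(1-r)N}$ at an upper tip and $e^{(1+r)N}$ at a lower tip. Each kind of tip misses one edge of the layer, but the two kinds in succession thicken every sublayer exponentially.

\paragraph{\textbf{The cascade.}}
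We superpose copies of the finger solution at scales $\Lambda^{-q}$, each centered on a tip of the preceding copy, with the repeating pattern upper, upper, lower. We need $\Lambda\ll e^N$, so the stability estimates may lose only a small power of $e^N$. A slight taper reduces the slope of the fingers to such a power, and an energy identity excludes exponential growth of perturbations. The layer then has thickness $O(t^m)$ where the interface has length scale $t$. The tip velocities of the generations add, which produces the logarithm in Theorem~\ref{thm:main}(iii).

\paragraph{\textbf{From an interface to a smooth solution.}}
We solve for the position of the layer starting near $t=0$, and for its thickness starting from $t=T$. The terms coupling the two equations are smoothed, and Schauder's theorem solves the coupled system. The result satisfies \eqref{eq:ipm} up to a force that vanishes to infinite order at $t=0$. The layer is monotone near the singular point, which gives $\nabla^2p\geq-C/t$. Errors then grow only by powers of $t$, and the force can be removed.

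Section~\ref{sec:operators} collects the interface operators. Section~\ref{sec:fingers} constructs one generation, Section~\ref{sec:cascade} the cascade, and Section~\ref{sec:layer} the thin layer. Section~\ref{sec:exact} proves Theorem~\ref{thm:main}. Two singular integral lemmas are proved in the appendix.

\subsection{Relevant Literature}

\paragraph{Smooth IPM solutions.}
The local theory is due to C\'ordoba, Gancedo, and Orive \cite{CGO}. We use that $H^k$ data, $k\geq3$, have a unique solution, which continues while its $H^3$ norm is bounded. Kiselev and Yao \cite{KY} proved growth of derivatives over infinite time. Besides the works discussed above, singularities are known in a class of infinite energy \cite{CPT} and for Lipschitz data in a wedge \cite{Dembski}.

\paragraph{Interfaces and layers.}
Fingering was analyzed by Saffman and Taylor \cite{ST}. The curves we use also form the ``hairclip'' solution of curve shortening flow. Self-similar Muskat solutions of small slope were constructed in \cite{GGNP}; our cascade requires large slopes. Our energy is the metric of Otto's gradient flow formulation \cite{Otto}. Descriptions of a diffuse layer by its level curves appear in \cite{DR,BCSW}.

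\section{Interface operators and the displacement energy}\label{sec:operators}

\subsection{The velocity of an interface}

Let the density equal $2$ below the graph of a smooth bounded function $F$ and $0$ above it. Put $\Delta_\alpha F(x)=(F(x)-F(x-\alpha))/\alpha$. The average $\V=\V[F]$ of the two one-sided velocities on the graph is
\begin{equation}\label{eq:V}
 \V_1-i\V_2=-\frac1\pi\int_\R\frac{dx'}{z-z'}
 =-\frac1\pi\int_\R\frac{d\alpha}{\alpha(1+i\Delta_\alpha F)}.
\end{equation}
Singular integrals are principal values, at zero and at infinity. With $s$ the arclength, put $\boldsymbol\tau=(x_s,y_s)$, $\nn=(-y_s,x_s)$, and $\sigma=x_s$. Thus $\sigma\nn=\nn_*(F_x)$, where $\nn_*(k)=(-k,1)/(1+k^2)$. The one-sided velocities are $\V-ry_s\boldsymbol\tau$, with $r=1$ below and $r=-1$ above. For $|r|\leq1$, the horizontal component of this vector is
\[
 U_r[F]=\V_1[F]-\frac{rF_x}{1+F_x^2}.
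\]
The stable Muskat equation is $F_t=M[F]$, where
\begin{equation}\label{eq:M}
 M[F]=\V_2-F_x\V_1=\frac1\pi\int_\R\partial_x\arctan(\Delta_\alpha F)\,d\alpha .
\end{equation}
It is locally well posed in $H^k(\R)$ for $k\geq3$ by the energy method \cite{CG}, which applies unchanged with a force in $C_tH^\infty$. Its linearization is $L_F=\partial_x\mathcal B_F$, with
\begin{equation}\label{eq:B}
 \mathcal B_F\phi=\frac1\pi\int_\R\frac{\Delta_\alpha\phi\,d\alpha}{1+(\Delta_\alpha F)^2}
 =-\V_1\phi-\frac1\pi\operatorname{Re}\int_\R\frac{\phi(x')\,dx'}{z-z'}.
\end{equation}

\subsection{The displacement energy}

Regard $\Phi\in H^\infty(\R)$ as a function on the graph. Let $\widetilde\Phi$ be its harmonic extension to both sides, and set $E=\int_{\R^2}|\nabla\widetilde\Phi|^2$. Flattening the graph by a shear shows that $\sqrt E$ and $\|\Phi\|_{\dot H^{1/2}}$ agree up to a factor $C(1+\|F_x\|_{L^\infty})$.

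\begin{lemma}[Displacement energy]\label{lem:energy}
Let $F(t)$ be a smooth family of Schwartz functions with $F_t=M[F]+g$. Suppose that
\begin{equation}\label{eq:structure}
 \V[F]+ge_2=\vartheta\,\nn_*(F_x)+\mathbf e(x,F(x)),\qquad|\vartheta|\leq1,
\end{equation}
where $\mathbf e$ is a Lipschitz vector field on $\R^2$ at each time. If $\Phi_t=\mathcal B_F\Phi_x+\Psi$, then
\[
 \frac d{dt}\sqrt E\leq C\operatorname{Lip}(\mathbf e)\sqrt E+C(1+\|F_x\|_{L^\infty})\|\Psi\|_{\dot H^{1/2}},
\]
with $C$ absolute.
\end{lemma}

\begin{proof}
Write $[\,\cdot\,]$ for the upper trace minus the lower trace, ``av'' for their average, and $\Phi_n^\pm$ for the normal derivatives of $\widetilde\Phi$. The graph moves with velocity $\mathbf v=\V+ge_2$. By \eqref{eq:B}, the derivative of $\Phi$ along $\mathbf v$ is
\[
 \dot\Phi=-\operatorname{Re}\Omega^{\rm av}+\Psi,\qquad
 \Omega(z)=\frac1\pi\int\frac{\Phi_s(s')\,ds'}{z-z'}.
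\]
Differentiating the Dirichlet integral over the two moving domains gives
\[
 E'=-2\int\dot\Phi\,[\Phi_n]\,ds+\mathcal J(\mathbf v),\qquad
 \mathcal J(\mathbf v)=\int\mathbf v\cdot[\mathsf T]\nn\,ds,\qquad
 \mathsf T=2\nabla\widetilde\Phi\otimes\nabla\widetilde\Phi-|\nabla\widetilde\Phi|^2I.
\]
The contribution of $\Psi$ is twice the Dirichlet product of $\widetilde\Psi$ and $\widetilde\Phi$, which gives the last term of the lemma. Assume now $\Psi=0$.

The function $\Theta=\partial_1\widetilde\Phi-i\partial_2\widetilde\Phi$ is holomorphic on each side. Moreover $[\Theta]z_s=-i[\Phi_n]$ and $[\Omega]z_s=-2i\Phi_s$. Cauchy's theorem for $\Omega\Theta$ and for $\Theta^2$ on each side yields
\begin{align*}
 2\int\operatorname{Re}\Omega^{\rm av}[\Phi_n]
 &=-4\int\Phi_s\operatorname{Re}\Theta^{\rm av}
 =-4\int\sigma\Phi_s^2+4\int y_s\Phi_s\Phi_n^{\rm av},\\
 2\int y_s\Phi_s\Phi_n^\pm&=\int\sigma\bigl(\Phi_s^2-(\Phi_n^\pm)^2\bigr).
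\end{align*}
Hence
\[
 E'=-\int\sigma\bigl(2\Phi_s^2+(\Phi_n^+)^2+(\Phi_n^-)^2\bigr)\,ds+\mathcal J(\mathbf v).
\]
The negative term absorbs $\mathcal J(\vartheta\sigma\nn)=\int\vartheta\sigma[\Phi_n^2]\,ds$. Since $\operatorname{div}\mathsf T=0$ on each side, $\mathcal J(\mathbf e)=-\int_{\R^2}\nabla\mathbf e:\mathsf T\leq C\operatorname{Lip}(\mathbf e)E$.
\end{proof}

\subsection{Multilinear estimates}

Put $\|\phi\|_{\X^k}=\|\phi\|_{\dot H^{3/4}}+\|\phi\|_{\dot H^k}$. Given $W\geq3$, a \emph{reference function} is a smooth even function $Y$ with
\[
 |\partial_x^{j+1}Y|\leq\mathsf B_j(1+|x|/W)^{-j}\qquad(j\geq0).
\]
A \emph{perturbation} is an element of $H^\infty(\R)$. Consider coefficients
\[
 c(x,\alpha)=\Upsilon(\Delta_\alpha Y_1,\dots,\Delta_\alpha Y_l),
\]
where each $Y_i$ is a reference function or a perturbation, and $\Upsilon$ is smooth with derivatives of polynomial growth. Call $c$ \emph{even} if $\Upsilon(-\,\cdot)=\Upsilon$. Set $\mathcal T_c\phi=\frac1\pi\int\partial_x(c\,\Delta_\alpha\phi)\,d\alpha$.

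\begin{lemma}[Multilinear estimates]\label{lem:multi}
Let $k\geq7$, let $Y$ be a reference function, and let $\phi,\psi$ be perturbations.
\begin{enumerate}
\item $\|\int c\,\Delta_\alpha\phi\,\alpha^{-1}d\alpha\|_{H^k}\leq C\|\phi\|_{\X^{k+2}}$.
\item If $c$ is even, then $\|\mathcal T_c\phi\|_{H^k}\leq C\|\phi\|_{\X^{k+1}}$.
\item For $F=Y+\psi$,
\[
 (\partial^kL_F\phi,\partial^k\phi)_{L^2}\leq-(1+\|F_x\|_{L^\infty}^2)^{-1}\|\phi\|_{\dot H^{k+1/2}}^2+C\|\phi\|_{\X^k}^2.
\]
\item For $F=Y+\phi$, the same bound holds with $M[F]-M[Y]$ in place of $L_F\phi$.
\end{enumerate}
The constants are polynomial in $\log W$, finitely many $\mathsf B_j$, and the norms of the perturbations that enter $c$ or $F$. These norms are taken in $\X^{k+2}$ for \textup{(i)}, in $\X^{k+1}$ for \textup{(ii)} and \textup{(iii)}, and in $\X^{\max\{k-1,7\}}$ for \textup{(iv)}.
\end{lemma}

The proof is in Appendix~\ref{sec:appendix}.

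\section{Construction of one generation of fingers}\label{sec:fingers}

We shall choose a large absolute integer $K$, and then $P$ large in terms of $K$ and $m$. Set
\begin{equation}\label{eq:parameters}
 \beta=P^{-1},\qquad W=P^K,\qquad\Lambda=W^5,\qquad N=2m\log\Lambda.
\end{equation}
These are the taper, the width of one generation, the ratio of consecutive scales, and the finger length. Note that $N$ is a multiple of $\log P$.

We write $a\ls a'$ if $a\leq CP^ba'$, where $C$ is independent of $P$ and $b$ depends only on the orders of differentiation involved. In particular, \emph{$b$ does not depend on $K$ or $m$}. The symbol $O_N(a)$ denotes a quantity bounded by $N^Ca$, with $C$ independent of $P$. Finally $\ee(t)=e^{-ct/N}$, where the absolute constant $c>0$ may be decreased finitely many times.

\subsection{The explicit solution}

For $t\geq0$, consider the closed curve in the cylinder $(\R/2\pi\mathbb Z)\times\R$ given by
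\[
 \Gamma_t=\{\sinh y=A\cos x\},\qquad A=e^{N-t},\qquad B=\sqrt{1+A^2}.
\]
The function $(\sinh y-A\cos x)/B$ has gradient of length one on $\Gamma_t$, and bounded derivatives within distance one of $\Gamma_t$. Thus $\Gamma_t$ has a tubular neighborhood of uniform width. Its length is $O(N)$. Its tangent and its curvature $\kappa$ satisfy
\begin{equation}\label{eq:geometry}
 \sigma=\frac{\cosh y}B,\quad y_s=-\frac{A\sin x}B,\quad\kappa=-\frac{\sinh y}B,\qquad
 \sigma_s=-\kappa y_s,\quad\kappa_s=-\sigma y_s,\quad y_{ss}=\kappa\sigma.
\end{equation}
In particular $|\partial_s^j\sigma|+|\partial_s^j\kappa|\leq C_j\sigma$. The normal velocity of $\Gamma_t$ is $\kappa$. If $D_t$ denotes the derivative along $\kappa\nn$, then
\begin{equation}\label{eq:Dt}
 D_t\,ds=-\kappa^2ds,\qquad[D_t,\partial_s]=\kappa^2\partial_s,\qquad D_t\sigma=\sigma y_s^2,\qquad D_ty_s=-\sigma^2y_s.
\end{equation}
Below, a prime denotes evaluation at the integration variable.

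\begin{lemma}[The finger solution and its linearization]\label{lem:finger}
On $\Gamma_t$ one has $\V=\kappa\nn=-\tanh y\,\sigma\nn$. In particular $\Gamma_t$ solves the Muskat equation. The linearized operator, acting on a normal displacement $\eta$, is
\[
 \mathcal L\eta=D_t\eta-\kappa^2\eta+\mathcal N(\sigma\eta),\qquad
 \mathcal N\psi=\frac1\pi\oint Q\,(\psi-\psi')\,ds',
\]
where $Q^{-1}=2\cosh(y-y')-2\cos(x-x')$.
\end{lemma}

\begin{proof}
The map $w=e^{iz}$ sends $\Gamma_t$ to the circle $|w+A|=B$ and the upper fluid to its interior. Define
\[
 (u_1-iu_2)^+=\frac{iAw}{1-Aw},\qquad(u_1-iu_2)^-=\frac{iA}{w+A}.
\]
These are holomorphic above and below $\Gamma_t$, respectively, and decay as $|y|\to\infty$. On the circle, $1-Aw=\bar w(w+A)$ and $z_s=e^{-ix}(w+A)/B$. Hence $(u_1-iu_2)^\pm z_s=i(A/B)e^{\pm ix}$, that is, $u^\pm=\kappa\nn\pm y_s\boldsymbol\tau$. This is the jump required by Darcy's law, so $u^\pm$ is the velocity and $\V=\kappa\nn$.

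Put $\eta\,ds=\phi\,dx$ in \eqref{eq:B} and periodize the kernel. The linearized equation becomes
\[
 D_t\eta-\kappa^2\eta=-\frac1{2\pi}\partial_s\oint\operatorname{Re}\cot\frac{z-z'}2\,\eta'\,ds'
 =\frac1\pi\,\mathrm{f.p.}\!\oint\operatorname{Re}\frac{z_s}{4\sin^2\frac{z-z'}2}\,\eta'\,ds',
\]
where f.p.\ is the finite part. Since $w$ and $w'$ lie on a circle,
\[
 \frac{z_sz_s'}{4\sin^2\frac{z-z'}2}=\frac{w_sw_s'}{(w-w')^2}=\partial_{s'}\frac{w_s}{w-w'}
\]
is positive, so it equals its modulus $Q$. The kernel above is therefore $Q\sigma'$. The last expression also shows that $\mathrm{f.p.}\oint Q\,ds'=0$.
\end{proof}

For $|s-s'|\leq1$, the function $Q-(s-s')^{-2}$ is uniformly smooth. Elsewhere $Q$ and its derivatives are $O(e^{-|y-y'|})$. Also
\begin{equation}\label{eq:kernel}
 \oint e^{-|y-y'|}\,ds'\leq C,\qquad\sigma'\leq e^{|y-y'|}\sigma.
\end{equation}

\subsection{The degenerate linear estimate}

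For a small absolute $c>0$, put $\|\eta\|_{(k)}=\sup_{t\geq0}e^{c(t-N)_+}\|\eta\|_{H^k(\Gamma_t)}$.

\begin{lemma}[Polynomial growth]\label{lem:degenerate}
If $\mathcal L\eta=\gamma$, and $\eta(0)$ and $\gamma(t)$ have zero mean, then
\[
 \|\eta\|_{(k)}\leq N^{C_k}\bigl(\|\eta(0)\|_{H^k}+\|\gamma\|_{(k)}\bigr).
\]
\end{lemma}

\begin{proof}
The equation reads $D_t(\eta\,ds)=\bigl(\frac1\pi\oint Q(\sigma'\eta'-\sigma\eta)\,ds'+\gamma\bigr)ds$. As $Q$ is positive and symmetric, $\eta$ keeps zero mean and $\frac d{dt}\|\eta\|_{L^1}\leq\|\gamma\|_{L^1}$. For $t\geq N$ we have $Q\sigma'\geq c_0>0$. Subtracting $c_0\oint\eta'\,ds'=0$ from the integral then improves the inequality by the term $-2c_0\|\eta\|_{L^1}$. This proves the estimate in $L^1$.

Let $\eta_j=\partial_s^j\eta$, $j\leq k$. By \eqref{eq:geometry}, $\sum_j\|\sigma\eta_j\|_{L^2}\simeq\|\sigma\eta\|_{H^k}$. By \eqref{eq:Dt} and the kernel bounds,
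\[
 \|D_t\eta_j+\mathcal N(\sigma\eta_j)\|_{L^2}\lesssim\|\sigma\eta\|_{H^k}+\|\gamma\|_{H^k}.
\]
For any $\psi$,
\[
 2\pi\oint\psi\,\mathcal N(\sigma\psi)
 =\iint Q\bigl(\sqrt\sigma\psi-\sqrt{\sigma'}\psi'\bigr)^2-\iint Q\bigl(\sqrt\sigma-\sqrt{\sigma'}\bigr)^2\psi\psi'.
\]
The last kernel is $O((\sigma+\sigma')e^{-|y-y'|})$, so the last term is $O(\|\sigma\psi\|_{L^2}\|\psi\|_{L^2})$. The first term on the right, together with $\|\sigma\psi\|_{L^2}^2$, controls $\|\sigma\psi\|_{H^{1/2}}^2$. Summing over $j$,
\[
 \frac d{dt}\|\eta\|_{H^k}^2+c_k\|\sigma\eta\|_{H^{k+1/2}}^2
 \leq C\|\eta\|_{H^k}\bigl(\|\sigma\eta\|_{H^k}+\|\gamma\|_{H^k}\bigr).
\]
Use Young's inequality and interpolate $\sigma\eta$ between $H^{k+1/2}$ and $L^1$. This gives
\[
 \frac d{dt}\|\eta\|_{H^k}^2\leq N^{-1}\|\eta\|_{H^k}^2+N^{C_k}\bigl(\|\eta\|_{L^1}^2+\|\gamma\|_{H^k}^2\bigr).
\]
For $t\geq N$ we have $\sigma\geq1/\sqrt2$, and the same interpolation replaces $N^{-1}$ by $-1$. Gr\"onwall's inequality finishes the proof.
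\end{proof}

\subsection{Tapering the fingers}

The slope of $\Gamma_0$ is $e^N$. We now reduce it to $O(P)$. Put $\kappa_0(t)=A/B$.

\begin{proposition}[Tapered fingers]\label{prop:taper}
For large $P$ there are a smooth function $G(x,t)$, $t\geq0$, even in $x$ and with $G(x+\pi,t)=-G(x,t)$, and a vector field $\mathbf e_G(x,y,t)$, with the following properties.
\begin{enumerate}
\item For each $k\geq0$, $|\nabla_{x,t}^kG|+|\nabla_{x,t}^k\V[G]|\ls\ee(t)$. Moreover $|G_t-M[G]|\ls W^{-1}\ee(t)$.
\item $\V[G]=-\tanh G\,\nn_*(G_x)+\mathbf e_G(x,G,t)$, and $|\mathbf e_G|+|\nabla_{x,y,t}\mathbf e_G|\leq\beta^{1/2}\ee(t)$.
\item For $\eps=\pm1$ and $|r|\leq1$, up to errors of size at most $\beta^{1/2}\ee(t)$,
\[
 \partial_xU_r[\eps G](0,t)=-\kappa_0(\kappa_0-\eps r),\qquad\V_2[\eps G](0,t)=-\eps\kappa_0.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
For the curve $z+\eta\nn$, $z\in\Gamma_t$, the Muskat equation takes the form $\mathcal L\eta=\mathcal Q(\eta)$. Near the diagonal, the periodized kernel in \eqref{eq:V} is $(s-s')^{-1}$ times a smooth function of difference quotients of the curve. Away from the diagonal it is uniformly smooth. Taylor's formula therefore gives, for small arguments,
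\[
 \|\mathcal Q(\eta)-\mathcal Q(\tilde\eta)\|_{H^k}\leq N^{C_k}\bigl(\|\eta\|_{H^{k+4}}+\|\tilde\eta\|_{H^{k+4}}\bigr)\|\eta-\tilde\eta\|_{H^{k+4}}.
\]
Set $\eta^0=0$ and solve the linear parabolic problems
\[
 \mathcal L\eta^{j+1}=\mathcal Q(\eta^j),\qquad\eta^{j+1}(0)=-\beta y.
\]
All iterates and sources are even in $x$ and change sign under $(x,y)\mapsto(x+\pi,-y)$, so they have zero mean. Lemma~\ref{lem:degenerate} gives $\|\eta^{j+1}-\eta^j\|_{(k)}=O_N(\beta^{j+1})$ for all fixed $j,k$. Take $\eta=\eta^K$. Then
\[
 \|\mathcal L\eta-\mathcal Q(\eta)\|_{(k)}=O_N(\beta^{K+1}),\qquad\|D_t^l\eta\|_{(k)}=O_N(\beta),
\]
where the bounds for $l\geq1$ follow by differentiating the equations.

We claim that the new curve is a graph. Its horizontal coordinate $\tilde x=x-\eta y_s$ satisfies
\[
 \tilde x_s=\sigma(1-\kappa\eta)-y_s\eta_s.
\]
Where $\sigma\geq\beta^{1/2}$, this is at least $\beta$. Consider a point with $\sigma\leq\beta^{1/2}$. Then $t\leq N$, and by \eqref{eq:Dt} the bound $\sigma\leq\beta^{1/2}$ held at all earlier times on the normal trajectory through this point. By \eqref{eq:geometry} and \eqref{eq:kernel}, $\partial_s\mathcal N(\sigma\eta^1)=O_N(\beta\sigma)$ pointwise. Thus $D_t\eta^1_s=O_N(\beta^{3/2})$ and $D_ty_s=O(\beta)$ on the trajectory. Initially $-y_s\eta_s^1=\beta y_s^2=\beta(1-\sigma^2)$. Since $\eta_s-\eta_s^1=O_N(\beta^2)$, we obtain $-y_s\eta_s=\beta+O_N(\beta^{3/2})$. Hence $\tilde x_s\geq\beta/2$ everywhere.

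Let $G$ be the function with this graph. In the variables $(s,t)$, the height of the curve and its velocity $\V$ have all derivatives $O_N(\ee(t))$. Passing to the variables $(x,t)$ costs a power of $\beta^{-1}$ that depends only on the order of differentiation. This proves (i).

The vector $\V+\tanh y\,\sigma\nn$ vanishes on $\Gamma_t$. Computed for the new curve, it is therefore $O_N(\beta\ee)$, together with its first derivatives in $(s,t)$. Extend it constantly along the normals of $\Gamma_t$ and cut it off in the tubular neighborhood. This gives (ii), with the better bound $O_N(\beta\ee)$. At $x=0$ we have $G_x=0$, while $\tanh G=\kappa_0$ and $G_{xx}=-\kappa_0$ up to $O_N(\beta\ee)$. Substituting in (ii) gives (iii), because $\V_1[-G]=\V_1[G]$ and $\V_2[-G]=-\V_2[G]$.
\end{proof}

Both $\int_0^\infty\kappa_0\,dt$ and $\int_0^\infty\kappa_0^2\,dt$ equal $N+O(1)$. Consequently
\begin{equation}\label{eq:strain-integral}
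 -\int_0^\infty\kappa_0(\kappa_0-\eps r)\,dt=-(1-\eps r)N+O(1),\qquad
 \int_0^\infty\bigl(-\kappa_0(\kappa_0-\eps r)\bigr)_+\,dt=O(1).
\end{equation}

\section{The Muskat cascade}\label{sec:cascade}

\subsection{Superposition of the generations}

For $q\geq1$ put $\ell_q=\Lambda^{-q}$. Let $\eps_q=-1$ if $3\mid q$, and $\eps_q=1$ otherwise. We localize $G$ by advancing its time variable away from the center:
\begin{equation}\label{eq:Fbar}
 G^q(x,t)=\eps_qG(x,t+x^2/W^2),\qquad
 \bar F(x,t)=\sum_{q\geq1}\ell_qG^q(x/\ell_q,t/\ell_q).
\end{equation}
Let $\V^q(x,t)$ and $U_r^q(x,t)$ be the values of $\V[\eps_qG]$ and $U_r[\eps_qG]$ at $(x,t+x^2/W^2)$. Generation $q$ retracts during the window $I_q=[\Lambda^{-1/2}\ell_q,\Lambda^{1/2}\ell_q]$.

The equation is invariant under $F\mapsto\ell^{-1}F(\ell x,\ell t)$. Accordingly we use the norms
\[
 \tn\phi_k=\sup_t\|t^{-1}\phi(t\,\cdot,t)\|_{\X^k},\qquad
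 \tn\phi_{\rm low}=\sup_tt^{-3/4}\|\phi(t)\|_{\dot H^{3/4}},
\]
over the time interval under discussion. A source $g$ is measured through $tg$. Let $Z=x\partial_x-1$.

\begin{lemma}[Error of the superposition]\label{lem:superposition}
The function $t^{-1}\bar F(t\,\cdot,t)$ is a reference function with $\mathsf B_j\ls1$. Moreover
\[
 \V[\bar F]=\sum_q(\V^q+w_q)\Bigl(\frac x{\ell_q},\frac t{\ell_q}\Bigr),\qquad
 \bar g:=\bar F_t-M[\bar F]=\sum_qg_q\Bigl(\frac x{\ell_q},\frac t{\ell_q}\Bigr),
\]
with $\|w_q(t)\|_{H^9}+\|g_q(t)\|_{H^9}\ls W^{-1/4}\ee(t)$. Finally $\tn{t\bar g}_9\ls W^{-1/4}$, and $\tn{tZ^i\bar g}_k<\infty$ for all $i\geq0$ and $k\geq1$.
\end{lemma}

\begin{proof}
Every derivative of $G^q$ is $\ls\ee(t+x^2/W^2)$. Summation gives $|\partial_x^{j+1}\bar F|\ls(t+|x|/W)^{-j}$. For $j=0$ one uses the additional factor $\min\{1,|x|\}$ that comes from the oddness of $\partial_xG^q$.

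Fix $q$, take $\ell_q$ as the unit of length and time, and let $Y$ be the sum of the generations of index less than $q$. It is a reference function, and $|\partial_x^{j+1}Y|\ls\Lambda^{-j}$. By parity, $|Y_x|+|\V_1[Y]|\ls|x|/\Lambda$. Define
\[
 w_q=\V[Y+G^q]-\V[Y]-\V^q,\qquad g_q=\partial_tG^q-M[Y+G^q]+M[Y].
\]
The sums in the lemma then telescope. Each bound below carries a factor $\ee(t)$, which we omit.

The integrands of $\V[G^q]$ and $\V^q$ differ by $c\psi/\alpha^2$, where $|c|+|\partial_\alpha c|\ls1$ and
\[
 \psi(x,\alpha)=G\bigl(x-\alpha,t+(x-\alpha)^2/W^2\bigr)-G\bigl(x-\alpha,t+x^2/W^2\bigr).
\]
We have $\|\psi\|_{L^2_x}\ls\min\{|\alpha|W^{-1/2},W^{1/2}\}$, and $\|\partial_\alpha(\psi/\alpha)\|_{L^2_x}\ls W^{-1/2}$ for $|\alpha|\leq1$. Since $\log W\ls1$, Minkowski's inequality gives $\|\V[G^q]-\V^q\|_{L^2}\ls W^{-1/2}$.

The integrand of $\V[Y+G^q]-\V[Y]-\V[G^q]$ is $c\,\Delta_\alpha Y\,\Delta_\alpha G^q/\alpha$, with $c$ as before. Here
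\[
 |\Delta_\alpha Y|+|\partial_\alpha\Delta_\alpha Y|\ls\Lambda^{-1/4}(1+|x|+|\alpha|)^{1/4},
\]
so the integral has $L^2$ norm $\ls\Lambda^{-1/4}W^{3/4}=W^{-1/2}$. Thus $\|w_q\|_{L^2}\ls W^{-1/2}$. By \eqref{eq:M},
\[
 g_q=\partial_tG^q-(\V^q+w_q)_2+(Y_x+\partial_xG^q)(\V^q+w_q)_1+\partial_xG^q\,\V_1[Y].
\]
Proposition~\ref{prop:taper}(i) and the bounds on $Y$ now give $\|g_q\|_{L^2}\ls W^{-1/2}$.

By Lemma~\ref{lem:multi}(i), $w_q$ and $g_q$ have $H^{36}$ norm $\ls W^{1/2}$. Interpolation gives the $H^9$ bound. The operator $\V$ commutes with the dilations generated by $Z$, and $Z^iY$ is again a reference function, with constants depending on $P$. So the same lemma gives $\|Z^ig_q\|_{H^k}\leq C(i,k,P)\ee(t)$. The last assertions follow from $\sum_q(t/\ell_q)^{j-1/2}\ee(t/\ell_q)\ls1$ for $j\geq3/4$.
\end{proof}

\begin{lemma}[Structure on a window]\label{lem:window}
Let $K$ be large. For $t\in I_q$, the pair $(\bar F,\bar g)$ satisfies \eqref{eq:structure}, and $\int_{I_q}\operatorname{Lip}(\mathbf e)\,dt\to0$ as $P\to\infty$, uniformly in $q$. Also, for $t\in I_q$ and $|r|\leq1$,
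\begin{equation}\label{eq:window}
 \bigl|\partial_xU_r[\bar F]-\ell_q^{-1}(\partial_xU_r^q)(x/\ell_q,t/\ell_q)\bigr|\ls W^{-1/4}t^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
Use the unit $\ell_q$, so that $\Lambda^{-1/2}\leq t\leq\Lambda^{1/2}$. Call a function of $x$ negligible if its derivative is $\ls W^{-1/4}/t$. The function $\bar g$ and the sum of the errors $w_j$ are negligible. So are the slopes and the velocities $\V^j$ of all generations $j\neq q$. Indeed, for $j<q$ their derivatives are $\ls\Lambda^{j-q}$, and for $j>q$ they carry the factor $\ee(\Lambda^{j-q}t)$.

Write $\bar F=G^q+Y$, so that $|Y_x|\ls|x|/\Lambda$. After multiplication by $\ee(t+x^2/W^2)$, the difference between $\bar F_x$ and $\eps_qG_x(x,t+x^2/W^2)$ is $\ls W^{-1}\ee(t)$ in $C^1$. This proves \eqref{eq:window}. With Proposition~\ref{prop:taper}(ii), it also shows that, up to a negligible function,
\[
 \V[\bar F]+\bar ge_2=-\tanh G^q\,\nn_*(\bar F_x)+\mathbf e_G\bigl(x,y-Y(x),t+x^2/W^2\bigr)\Big|_{y=\bar F}.
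\]
When $\eps_q=-1$, the first argument of $\mathbf e_G$ is shifted by $\pi$. The last field has Lipschitz constant $O(\beta^{1/2}\ee(t))$ in the plane. Extend the negligible part constantly in $y$. The integral over the window is then $O(\beta^{1/2}N+P^bW^{-1/4}\log\Lambda)$.
\end{proof}

\subsection{The low-frequency estimate}

In the rest of this section, $0<t_0<T\leq\ell_1$, and time ranges over $[t_0,T]$. No constant depends on $t_0$ or $T$.

\begin{lemma}[Low frequencies]\label{lem:low}
Let $\psi\in C^1_tH^\infty$ satisfy $\psi_t=L_{\bar F}\psi+\gamma$ and $\psi(t_0)=0$. With $\delta=\tn{t\gamma}_{\rm low}$,
\[
 \tn\psi_{\rm low}\ls\delta+\delta^{1/2}\tn\psi_2^{1/2}.
\]
\end{lemma}

\begin{proof}
Rescale so that the time at which we estimate $\psi$ is $1$. Then $\|\gamma(t)\|_{\dot H^{3/4}}\leq\delta t^{-1/4}$. Let $\Pi$ be the projection to frequencies $|\xi|\leq\lambda\leq1$. Lemma~\ref{lem:multi}(ii), applied at scale $t$, gives
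\[
 \|L_{\bar F}\Pi\phi\|_{L^2}\ls t^{-1/4}\|\phi\|_{\dot H^{3/4}}\qquad(t\leq1).
\]
Also $\Pi:L^2\to\dot H^{3/4}$ has norm $\lambda^{3/4}$. For a suitable $\lambda$ with $\lambda^{-1}\ls1$, the solution of
\[
 \partial_t\psi^\flat=\Pi L_{\bar F}\Pi\psi^\flat+\Pi\gamma,\qquad\psi^\flat(t_0)=0,
\]
therefore satisfies $\|\psi^\flat\|_{\dot H^{3/4}}\leq C\delta$ for $t\leq1$.

The difference $\psi^\sharp=\psi-\psi^\flat$ solves the linearized equation with source $(I-\Pi)(L_{\bar F}\psi^\flat+\gamma)$. This source has $\dot H^{-1/2}$ norm $\ls\delta t^{-1/4}$. The equation shows that $\psi^\sharp$ has a primitive in $H^\infty$, to which we apply Lemma~\ref{lem:energy}. By Lemma~\ref{lem:window}, the Gr\"onwall factor is at most $2$ on each window, hence at most $Ct^{-1/2}$ on $[t,1]$. Thus
\[
 \|\psi^\sharp(1)\|_{\dot H^{-1/2}}\ls\delta\int_0^1t^{-3/4}\,dt.
\]
Conclude with $\|\psi^\sharp\|_{\dot H^{3/4}}^2\leq\|\psi^\sharp\|_{\dot H^{-1/2}}\|\psi^\sharp\|_{\dot H^2}$.
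\end{proof}

\subsection{The forced cascade}

\begin{proposition}[Stability of the cascade]\label{prop:muskat}
Let $K$, and then $P$, be large. Let $g\in C([t_0,T];C^\infty)$ be even and supported in $|x|\leq1$, with $|g|\leq t^{-1/4}$ and $\tn{tg}_9\leq W^{-1/4}$. Then
\[
 \widehat F_t=M[\widehat F]+g,\qquad\widehat F(t_0)=\bar F(t_0),
\]
has a unique smooth even solution on $[t_0,T]$, and the following hold.
\begin{enumerate}
\item $|\widehat F-\bar F|\leq Ct^{3/4}$, and $|\partial_x^{j+1}\widehat F|\leq C_j(t+|x|)^{-j}$ for $j\geq0$.
\item For $t\in I_q$ and $|r|\leq1$, $\bigl|\partial_xU_r[\widehat F]-\ell_q^{-1}(\partial_xU_r^q)(x/\ell_q,t/\ell_q)\bigr|\leq W^{-1/5}t^{-1}$.
\item $\V_2[\widehat F](0,t)\leq C-\log(1/t)/(4\log\Lambda)$.
\end{enumerate}
Here $C$ depends only on the parameters \eqref{eq:parameters}. The constant $C_j$ depends in addition on the norms $\tn{tZ^ig}_k$ with $k\geq9$ and $i+k\leq j+9$.
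\end{proposition}

\begin{proof}
Put $\phi=\widehat F-\bar F$ and $\gamma=g-\bar g$, so that $\phi_t=M[\bar F+\phi]-M[\bar F]+\gamma$. Work on an interval where $\tn\phi_9\leq1$. Let $\mathcal E_k=t^{2k-3}\|\phi\|_{\dot H^k}^2$. Apply Lemma~\ref{lem:multi}(iv) at scale $t$, and interpolate $\dot H^k$ between $\dot H^{3/4}$ and $\dot H^{k+1/2}$. This gives $t\mathcal E_k'\leq-\mathcal E_k+C(\tn\phi_{\rm low}^2+\tn{t\gamma}_k^2)$, and hence
\begin{equation}\label{eq:high}
 \tn\phi_k\leq C\bigl(\tn\phi_{\rm low}+\tn{t\gamma}_k\bigr).
\end{equation}
For $k=9$ the constant is $\ls1$. For $k>9$ it depends on $\tn\phi_{k-1}$.

The function $M[\bar F+\phi]-M[\bar F]-L_{\bar F}\phi$ equals $\mathcal T_c\phi$ for an even coefficient that contains a factor $\Delta_\alpha\phi$. By Lemma~\ref{lem:multi}(ii), Lemma~\ref{lem:low} applies with $\delta\ls\tn{t\gamma}_9+\tn\phi_9^2$. Together with \eqref{eq:high}, this gives $\tn\phi_9\ls W^{-1/4}+\tn\phi_9^2$. The power of $P$ in this estimate does not depend on $K$. For large $K$, a continuity argument therefore gives existence on $[t_0,T]$ and
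\begin{equation}\label{eq:small}
 \tn\phi_9\ls W^{-1/4}.
\end{equation}
Induction in \eqref{eq:high} bounds every $\tn\phi_k$.

Next let $\psi_t=L_{\widehat F}\psi+\gamma'$ with $\psi(t_0)=0$. Lemma~\ref{lem:multi}(iii) gives \eqref{eq:high} for $\psi$, with a constant that depends on $\tn\phi_{k+1}$ and is $\ls1$ for $k=8$. By Lemma~\ref{lem:multi}(ii) and \eqref{eq:small}, $\tn{t(L_{\widehat F}-L_{\bar F})\psi}_{\rm low}\ls W^{-1/4}\tn\psi_8$. This term can be absorbed after applying Lemma~\ref{lem:low}. We obtain, first for $k=8$ and then for all $k\geq8$,
\begin{equation}\label{eq:linear}
 \tn\psi_k\leq C\tn{t\gamma'}_k.
\end{equation}

For derivatives in $Z$ we use the parameter trick of Angenent \cite{Angenent}. Write $\phi^{(s)}(x)=e^{-s}\phi(e^sx)$. Then
\[
 \partial_t\phi^{(s)}=e^{-s}\bigl(M[\bar F^{(s)}+\phi^{(s)}]-M[\bar F^{(s)}]\bigr)+\gamma^{(s)}.
\]
On $[t_0,T]$ the data of this equation depend smoothly on $s$ in every $H^k$, and so does its solution. The function $\arctan(k+k')-\arctan k$ is odd and vanishes for $k'=0$. Differentiating $i$ times at $s=0$ therefore gives
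\[
 \partial_tZ^i\phi=L_{\widehat F}Z^i\phi+\sum_{l<i}\mathcal T_{c_l}Z^l\phi+Z^i\gamma,
\]
where the $c_l$ are even coefficients formed from $Z^j\bar F$, $j\leq i$, and $Z^j\phi$, $j<i$. By \eqref{eq:linear} and Lemma~\ref{lem:multi}(ii), $\tn{Z^i\phi}_k$ is bounded in terms of $\tn{tZ^i\gamma}_k$ and $\tn{Z^l\phi}_{k+1}$, $l<i$. This induction never increases $i+k$. Sobolev embedding now bounds $t^j\partial_x^{j+1}\phi$ and $x^j\partial_x^{j+1}\phi$. Also $|\phi_t|\leq C\log(1/t)+t^{-1/4}$. This proves (i).

Part (ii) follows from \eqref{eq:window}, \eqref{eq:small}, and Lemma~\ref{lem:multi}(i). That lemma also gives $\V[\widehat F]-\V[\bar F]=O(1)$. Let $\nu=\log(1/t)/\log\Lambda$. By Lemma~\ref{lem:superposition} and Proposition~\ref{prop:taper}(iii), each generation $q\leq\nu$ contributes $-\eps_q+O(\beta^{1/2})$ to $\V_2[\bar F](0,t)$. The others contribute $O(1)$ in total. Since $\eps_q$ has average $1/3$, (iii) follows.
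\end{proof}

\section{Construction of the thin layer}\label{sec:layer}

\subsection{Level curves of a drop}

Let $\mathbb S=\R/2\pi\mathbb Z$. Fix a smooth embedding $\Xi:\mathbb S\times[-y_0,y_0]\to\R^2$ that preserves area and orientation, commutes with $x\mapsto-x$, and is the identity for $|x|\leq1$. We require that its image has diameter less than $\pi$, and that $y<0$ is the inner side of the curve $y=0$. To obtain $\Xi$, take normal coordinates around a smoothed stadium of length $2\pi$ whose top contains $[-1,1]\times\{0\}$, and reparametrize the normal variable by area. We regard the image as a subset of $\D$.

Now fix $K$ and $P$ so large that Proposition~\ref{prop:muskat} holds, that $|\bar F|\leq y_0/4$, and that the inequalities between parameters in the proof of Lemma~\ref{lem:thickness} hold. From here on constants may depend on $P$, but never on $t_0$. Until $T$ is fixed, they do not depend on $T$ either. The singular point will be $z_*=(0,y_*)$, where $y_*=\bar F(0,0)$. By \eqref{eq:Fbar}, $|\bar F-y_*|\lesssim|x|+t^{3/4}$.

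Fix a smooth nonincreasing function $r(a)$ with $r=1$ for $a\leq-1$ and $r=-1$ for $a\geq1$. Let $f(x,a)$ be defined on $\mathbb S\times[-1,1]$, with $|f|<y_0$ and $h=\partial_af>0$. Its \emph{density} equals $1+r(a)$ at the point $\zeta(x,a)=\Xi(x,f(x,a))$, equals $2$ inside these curves, and equals $0$ outside them. Let $v(x,a)$ be the velocity of this density at $\zeta(x,a)$, expressed in the chart. Put $F=f(\cdot,0)$. Let $v^{\rm in}$ and $v^{\rm out}$ be the one-sided velocities, in the chart, of the sharp drop bounded by $y=F(x)$, and set
\[
 v^F(x,a)=\tfrac12(1+r(a))v^{\rm in}(x)+\tfrac12(1-r(a))v^{\rm out}(x).
\]
Finally define
\[
 d(x,t)=\bigl(t^2+4\sin^2(x/2)\bigr)^{1/2},\qquad
 \wn g_k=\sup\Bigl(|g|+\sum_{j=1}^kd^{j-1/2}|\partial_x^jg|\Bigr),
\]
where the supremum is over all variables.

\begin{lemma}[Velocity of a thin layer]\label{lem:cauchy}
Suppose $|\partial_x^{j+1}F|\lesssim d^{-j}$ for $j\leq k+4$. Then
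\[
 |v^F|\lesssim1+|\log d|,\qquad|\partial_x^jv^F|\lesssim d^{-j}\quad(1\leq j\leq k).
\]
The same bounds hold for $\V[\widehat F]$ on $|x|\leq2$, in terms of the constants $C_j$, $j\leq k+4$, of Proposition~\ref{prop:muskat}. Suppose also that $\sup h$ is small, that $h\lesssim d^2$, and that $|\partial_x^jh|\lesssim d^{-j}h$ for $j\leq k+4$. Then $\wn{v-v^F}_k\lesssim1$.
\end{lemma}

The proof is in Appendix~\ref{sec:appendix}. The level curves move with the fluid exactly when $\mathcal E=f_t+v_1f_x-v_2$ vanishes. Since the chart preserves area, incompressibility gives
\begin{equation}\label{eq:kinematic}
 \partial_a\mathcal E=h_t+\partial_x(v_1h).
\end{equation}

\subsection{The smoothed system}

Fix even cutoffs $\chi_0\in C_c^\infty(-1,1)$ and $\chi_1\in C_c^\infty(-2,2)$, with $\chi_0=1$ on $[-\frac12,\frac12]$ and $\chi_1=1$ on $[-1,1]$. Let $\omega$ be an even Schwartz function whose Fourier transform equals one near zero. With $e^{sd\partial_x}$ the flow of the vector field $d\,\partial_x$ on $\mathbb S$, put
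\[
 Sg(x)=\int_\R\mu^{-1}\omega(s/\mu)\chi_0(s)\,g(e^{sd\partial_x}x)\,ds,\qquad\mu=t^{1/200}.
\]
This is a convolution in the variable $\int dx/d$, and $d$ changes by a bounded factor on the support of the kernel. The operator preserves parity, and for $k\geq1$,
\begin{equation}\label{eq:S}
 \wn{Sg}_k+\wn{t^{1/8}Sg}_{k+25}\lesssim\wn g_k,\qquad|g-Sg|\lesssim t^{k/200}\wn g_k.
\end{equation}

Let $\mathcal K$ be the set of pairs $R=(R_0(x,t),R_1(x,a,t))$, defined for $t\in[t_0,T]$, such that $R$ and $\partial_xR$ are continuous, $R_0$ is even in $x$, $R_1$ is odd in $x$, and $\wn R_1\leq T^{-1/16}$. Given $R\in\mathcal K$, put $g=\chi_0SR_0$. The embedding $\dot W^{1,4/3}\subset\dot H^{3/4}$ and \eqref{eq:S} give
\begin{equation}\label{eq:input}
 \tn{tZ^ig}_l\lesssim T^{1/8}\wn R_k,\qquad
 |\partial_x^jSR|\lesssim T^{1/8}\wn R_k\,t^{-1/4}d^{1/4-j},
\end{equation}
for $l,j\geq1$ with $i+l\leq k+25$ and $j\leq k+25$. For small $T$, Proposition~\ref{prop:muskat} therefore provides $\widehat F$. Define
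\begin{equation}\label{eq:system}
\begin{gathered}
 F=\chi_1\widehat F+\int_{t_0}^t(1-\chi_0)SR_0\,ds,\qquad U=\chi_1U_{r(a)}[\widehat F]+SR_1,\\
 h_t+\partial_x(Uh)=0,\qquad h|_{t=T}=T^m,\qquad f=F+\int_0^ah\,da'.
\end{gathered}
\end{equation}
Then $F=\widehat F$ for $|x|\leq\frac12$, and $F_t=\chi_1M[\widehat F]+SR_0$. With $v$ the velocity associated to $f$, define $\mathcal M(R)=R'$ by
\begin{equation}\label{eq:map}
 R_0'=(v_2-F_xv_1)|_{a=0}-\chi_1M[\widehat F],\qquad R_1'=v_1-\chi_1U_{r(a)}[\widehat F].
\end{equation}

By \eqref{eq:input}, Proposition~\ref{prop:muskat}(i), and the first part of Lemma~\ref{lem:cauchy},
\begin{equation}\label{eq:U}
 |\partial_x^{j+1}F|\lesssim d^{-j}\quad(j\leq k+16),\qquad
 |\partial_x^jU|\lesssim t^{-1/4}d^{1/4-j}\quad(1\leq j\leq k+12).
\end{equation}
Here and in the next two lemmas, constants depend on $R$ only through an upper bound for $T^{1/8}\wn R_k$. For $k=1$ they are thus uniform on $\mathcal K$.

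\begin{lemma}[Thickness of the layer]\label{lem:thickness}
For small $T$,
\[
 T^md^C\lesssim h\lesssim\min\{d,T\}^m,\qquad|\partial_x^j\log h|\lesssim d^{-j}\quad(1\leq j\leq k+11).
\]
\end{lemma}

\begin{proof}
Fix $(x,a,t)$, and put $d_0=d(x,t)$ and $r=r(a)$. Let $X(s)$, $t\leq s\leq T$, be the trajectory of $U(\cdot,a,\cdot)$ with $X(t)=x$. Then
\[
 h(x,a,t)=T^mJ(T),\qquad J(s)=\partial_xX(s)=\exp\int_t^sU_x(X(s'),a,s')\,ds'.
\]
By oddness and \eqref{eq:U}, $|U|\lesssim(d/s)^{1/4}$ at time $s$. Hence $d(X(s),s)^{3/4}=d_0^{3/4}+O(s^{3/4})$. Since also $d\geq s$, we get $d(X(s),s)\simeq d_0+s$. Consequently $J(s)\simeq1$ for $s\lesssim d_0$, and $J(s)\gtrsim d_0^C$ for all $s$. We claim that
\begin{equation}\label{eq:J}
 J(s)\lesssim\min\{1,(d_0/s)^m\}.
\end{equation}

We may assume $d_0\leq T$, so that $|X|\leq\frac12$. For small $T$, Proposition~\ref{prop:muskat}(ii) holds in this region for $U$, with error $2W^{-1/5}/s$. Integrate it from $x=0$. Since $W^{-1/5}\log\Lambda$ is small and $|U_r^q|\ls\ee$, the window $I_q$ changes $|X|$ into at most $2|X|+\frac12\Lambda^{1/2}\ell_q$. Thus it changes a value $\iota$ of the ratio $|X|/s$ into at most $2\iota/\Lambda+\frac12$. The ratio is $O(1)$ for $s\geq d_0$. After boundedly many windows it is therefore at most one at the start of each window.

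Consider such a window, in the unit $\ell_q$. Initially $|X|\leq\Lambda^{-1/2}$. For $|x|\leq\Lambda^{-1/4}$, Proposition~\ref{prop:taper}(i) and (iii) give
\[
 \bigl|U_x+\kappa_0(\kappa_0-\eps_qr)\bigr|\leq2\beta^{1/2}\ee(s)+2W^{-1/5}/s.
\]
The right side has integral at most one over the window. By \eqref{eq:strain-integral}, $|X|$ and $J$ grow at most by an absolute factor, so $|X|\leq\Lambda^{-1/4}$ throughout. Over the whole window, $\log J$ changes by $-(1-\eps_qr)N+O(1)$, with an absolute constant. Three consecutive windows give
\[
 -(3-r)N+O(1)\leq-4m\log\Lambda+O(1)\leq-3m\log\Lambda.
\]
This proves \eqref{eq:J} and the bounds on $h$.

Suppose inductively that $|\partial_x^lX(s)|\lesssim d_0^{1-l}$ for $1\leq l\leq j$. The chain rule and \eqref{eq:U} give
\[
 |\partial_x^j\log J|\lesssim\sum_{i=1}^jd_0^{i-j}\int_0^\infty s^{-1/4}(d_0+s)^{-3/4-i}\,ds\lesssim d_0^{-j}.
\]
Since $J\lesssim1$, this gives the hypothesis for $l=j+1$ and completes the proof.
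\end{proof}

\begin{lemma}[Fixed point]\label{lem:fixed}
There is $T>0$ such that, for every $t_0\in(0,T)$, the map $\mathcal M$ has a fixed point $R\in\mathcal K$. For every $k$, $\wn R_k$ is bounded independently of $t_0$.
\end{lemma}

\begin{proof}
We first show that $\wn{\mathcal M(R)}_{k+1}\lesssim1$. For small $T$ we have $|f|<y_0/2$. Since $m\geq2$, Lemma~\ref{lem:cauchy} applies at order $k+1$. Where $d\gtrsim1$, it bounds each term of \eqref{eq:map} separately.

In a fixed ball around $z_*$, the sharp drop and the graph of $\widehat F$ have the same vorticity. Their velocities differ there by a harmonic field with uniformly bounded derivatives. Hence, for $x$ near zero, the difference
\[
 \mathbf d=v-\bigl(\V[\widehat F]-r(a)y_s\boldsymbol\tau\bigr)
\]
satisfies $\wn{\mathbf d}_{k+1}\lesssim1$. In this region $R_1'=\mathbf d_1$ and $R_0'=(\mathbf d_2-F_x\mathbf d_1)|_{a=0}$. The function $\mathbf d_1$ is odd, so $|\mathbf d_1|\lesssim d^{1/2}$, and thus $\wn{F_x\mathbf d_1}_{k+1}\lesssim1$. This proves the estimate.

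For $k=1$ the constant is independent of $T$. Fix $T$ so small that $\mathcal M(\mathcal K)\subset\mathcal K$. Give $\mathcal K$ the topology of uniform convergence of $R$ and $\partial_xR$; it is closed and convex. For fixed $t_0$, the densities are uniformly Lipschitz in space and time, so their velocities are uniformly H\"older. Also $\widehat F$ is uniformly Lipschitz in time with values in $H^8$. Thus $\mathcal M(\mathcal K)$ is bounded in $C^2_x$ and equicontinuous in $(a,t)$, and so it is precompact. If $R^n\to R$, these bounds and uniqueness for the Muskat and transport equations give $\mathcal M(R^n)\to\mathcal M(R)$. Schauder's theorem provides a fixed point. The estimate of $\wn{\mathcal M(R)}_{k+1}$ in terms of $\wn R_k$ then bounds all its norms by induction.
\end{proof}

\subsection{The approximate solution}

Call a quantity \emph{flat} if it is $O(t^l)$ for every $l$, uniformly in $t_0$.

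\begin{proposition}[Approximate solution]\label{prop:approx}
The density $\bar\rho$ of the fixed point belongs to $C^1([t_0,T];C_c^\infty)$, is even in $x$, and takes values in $[0,2]$. Let $\bar u$ and $\bar p$ be its velocity and pressure. Uniformly in $t_0$, the following hold.
\begin{enumerate}
\item $\|\bar\rho(t)\|_{C^k}\lesssim t^{-C_k}$. Outside any neighborhood of $z_*$, all spatial derivatives of $\bar\rho$ are bounded.
\item The force $\mathcal F=\partial_t\bar\rho+\bar u\cdot\nabla\bar\rho$ is flat in every $H^k$.
\item $\nabla^2\bar p\geq-Ct^{-1}I$.
\item Near $z_*$, one has $\bar\rho=1\mp1$ where $\pm(y-y_*)\geq C(|x|+t^{3/4})$.
\item The points $\bar X_\pm=(0,f(0,\pm1,t))$ satisfy $\bar\rho(\bar X_\pm)=1\mp1$, $|\bar X_\pm-z_*|\lesssim t^{3/4}$, and $|\bar X_+-\bar X_-|\lesssim t^m$. The difference $\partial_t\bar X_\pm-\bar u(\bar X_\pm)$ is flat.
\item $\|\bar u(t)\|_{L^\infty}\geq c\log(1/t)-C$.
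\end{enumerate}
\end{proposition}

\begin{proof}
Put $\mathsf u=(\bar u_1-i\bar u_2)\circ\zeta$. In the variables $(x,a)$, the equations $\operatorname{div}\bar u=0$ and $\operatorname{curl}\bar u=-\partial_x\bar\rho$ become
\begin{equation}\label{eq:divcurl}
 \zeta_x\,\partial_a\mathsf u=\zeta_a\,\partial_x\mathsf u-r'(a)\operatorname{Im}\zeta_x.
\end{equation}
Call a function tempered if it and each of its $x$ derivatives are bounded by negative powers of $d$. The functions $h$ and $v$ are tempered. Suppose the same is true of their $a$ derivatives through order $l$. By \eqref{eq:divcurl}, $\partial_a^{l+1}v$ is tempered. By \eqref{eq:map} and \eqref{eq:system}, so is $\partial_a^{l+1}U$. The derivatives of the trajectory $X(s)$ in $(x,a)$ solve linear equations with propagator $J(s)/J(s')\lesssim d_0^{-C}$, and $d\gtrsim d_0$ on the trajectory. Hence $\partial_a^{l+1}h$ is tempered. By induction all $a$ derivatives of $h$ and $v$ are tempered. Since $h\gtrsim d^C$ and $|\zeta-z_*|\lesssim d^{3/4}$, this proves (i).

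At the fixed point, \eqref{eq:kinematic}, \eqref{eq:system}, and \eqref{eq:map} give
\[
 \mathcal E=(S-I)R_0+\int_0^a\partial_x\bigl(h\,(I-S)R_1\bigr)\,da',\qquad
 \mathcal F\circ\zeta=-\frac{r'(a)}h\,\mathcal E.
\]
By \eqref{eq:S} and Lemma~\ref{lem:fixed}, $(I-S)R$ is flat in $L^\infty$. Its derivatives in $(x,a)$ are bounded by negative powers of $t$, so they are flat by interpolation. This proves (ii), and also the last assertion of (v), because $v_1=0$ at $x=0$. The rest of (iv) and (v) follows from Proposition~\ref{prop:muskat}(i) and Lemma~\ref{lem:thickness}. Part (vi) follows from Proposition~\ref{prop:muskat}(iii), since $v_2=\V_2[\widehat F]+R_0$ at $x=a=0$.

It remains to prove (iii). Outside a small fixed ball around $z_*$, the Hessian is bounded by (i). Inside the ball the chart is the identity. Differentiating $\nabla\bar p=-\bar u-\bar\rho e_2$ along a level curve gives $|\nabla^2\bar p\,\boldsymbol\tau|\leq|\partial_xv|\lesssim1/t$. In the layer, therefore,
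\[
 \nabla^2\bar p=\Delta\bar p\;\nn\otimes\nn+O(1/t),\qquad\Delta\bar p=-\partial_y\bar\rho=-r'(a)/h\geq0.
\]
In particular $\nabla^2\bar p=O(1/t)$ on the curves $a=\pm1$. In the rest of the ball $\nabla^2\bar p$ is harmonic, so it is $O(1/t)$ by the maximum principle.
\end{proof}

\section{Removal of the force and blow-up}\label{sec:exact}

\subsection{The linearized equation}

For a smooth solution $\rho$ of \eqref{eq:ipm}, put $\mathcal L_\rho\theta=\partial_t\theta+u\cdot\nabla\theta+u[\theta]\cdot\nabla\rho$. We include the proof of the following estimate of \cite{Zheng,Dai}.

\begin{lemma}[One-sided pressure bound]\label{lem:linear-ipm}
Suppose $\nabla^2p\geq-C_0t^{-1}I$ and $\theta(t_0)=0$. Then, for $t\leq1$,
\[
 \|\theta(t)\|_{L^2}\leq\bigl(1+\|\nabla\rho(t)\|_{L^\infty}\bigr)\int_{t_0}^ts^{-C_0}\|\mathcal L_\rho\theta(s)\|_{L^2}\,ds.
\]
\end{lemma}

\begin{proof}
Solve $\partial_t\xi+u\cdot\nabla\xi-\xi\cdot\nabla u=u[\theta]$ with $\xi(t_0)=0$. The field $\xi$ is divergence free, and has zero mean on the torus. The function $\theta_0=\theta+\xi\cdot\nabla\rho$ satisfies $(\partial_t+u\cdot\nabla)\theta_0=\mathcal L_\rho\theta$, so $\|\theta_0\|_{L^2}\leq\int_{t_0}^t\|\mathcal L_\rho\theta\|_{L^2}$. Darcy's law gives
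\[
 \frac12\frac d{dt}\|\xi\|_{L^2}^2=-\int\xi\cdot\nabla^2p\,\xi-\int\xi_2\theta_0
 \leq\frac{C_0}t\|\xi\|_{L^2}^2+\|\xi\|_{L^2}\|\theta_0\|_{L^2}.
\]
Integrate, and use $\theta=\theta_0-\xi\cdot\nabla\rho$.
\end{proof}

\subsection{The exact solution}

\begin{proposition}[Removal of a flat force]\label{prop:exact}
There is $T_1\in(0,T]$ such that, for every $t_0\in(0,T_1)$, the solution of \eqref{eq:ipm} with $\rho(t_0)=\bar\rho(t_0)$ is smooth on $[t_0,T_1]$. The difference $\rho-\bar\rho$ is flat in every $H^k$.
\end{proposition}

\begin{proof}
We first construct derivatives that commute with the approximate transport. Let $\Psi_s$ be the flow of $\bar u$ from time $t$ to time $s\geq t$. Then
\[
 \partial_s\Psi_s=-\nabla\bar p(\Psi_s,s)-\Bigl(\bar\rho(\cdot,t)+\int_t^s\mathcal F(\Psi_{s'},s')\,ds'\Bigr)e_2.
\]
Differentiate in space and use Proposition~\ref{prop:approx}(i)--(iii). This gives $|\nabla\Psi_s|\lesssim t^{-C}$. The inverse matrix obeys the same bound because the determinant is one. Higher derivatives solve linear equations with propagator $\nabla\Psi_s(\nabla\Psi_{s'})^{-1}$, so they too are bounded by negative powers of $t$. The vector fields $\mathsf D_i=((\nabla\Psi_T)^{-1}e_i)\cdot\nabla$ commute with $\partial_t+\bar u\cdot\nabla$. The norms $\sum_{|\gamma|\leq k}\|\mathsf D^\gamma\theta\|_{L^2}$ and $\|\theta\|_{H^k}$ agree up to powers of $t$.

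The difference $\theta=\rho-\bar\rho$ solves
\[
 (\partial_t+\bar u\cdot\nabla)\theta+u[\theta]\cdot\nabla\bar\rho+u[\theta]\cdot\nabla\theta=-\mathcal F.
\]
Apply $\mathsf D^\gamma$ with $|\gamma|\leq k$. For a Lipschitz function $a$, the operator $[a,u[\,\cdot\,]]\nabla$ is bounded on $L^2$ with norm $O(\|\nabla a\|_{L^\infty})$ \cite{Calderon}. Hence $[\mathsf D^\gamma,u[\,\cdot\,]]$ maps $H^{k-1}$ to $L^2$ with norm $O(t^{-C})$. With the usual product estimates, we get
\[
 \|\mathcal L_\rho\mathsf D^\gamma\theta\|_{L^2}\lesssim t^{-C}\bigl(\|\mathcal F\|_{H^k}+\|\theta\|_{H^{k-1}}+\|\theta\|_{H^3}\|\theta\|_{H^k}\bigr),
\]
where the middle term is absent for $k=0$. While $\|\theta\|_{H^3}\leq1$, the exact pressure satisfies $\nabla^2p\geq-C_0t^{-1}I$. Lemma~\ref{lem:linear-ipm} then gives, for increasing exponents $b_k>0$,
\begin{equation}\label{eq:volterra}
 \|\theta(t)\|_{H^k}\lesssim\int_{t_0}^ts^{-b_k}\bigl(\|\mathcal F\|_{H^k}+\|\theta\|_{H^{k-1}}+\|\theta\|_{H^3}\|\theta\|_{H^k}\bigr)\,ds.
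\end{equation}

Assume $\|\theta\|_{H^3}\leq t^{b_3}$ on an initial interval. Gr\"onwall's inequality, applied to \eqref{eq:volterra} for $k=0,1,2,3$ in turn, shows that $\|\theta\|_{H^3}$ is flat there. In particular $\|\theta\|_{H^3}\leq Ct^{b_3+1}$. This improves the assumption for $t\leq T_1:=\min\{T,1/(2C)\}$, so the solution continues to $T_1$. The coefficient $s^{-b_k}\|\theta\|_{H^3}$ is now bounded for every $k$, and induction in \eqref{eq:volterra} gives flatness in every $H^k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\rho$ be the solution of Proposition~\ref{prop:exact}. It takes values in $[0,2]$, and $\|\nabla\rho\|_{L^\infty}\lesssim t^{-C}$. The logarithmic inequality for singular integrals gives $\|u\|_{L^\infty}\lesssim\log(1/t)$. This is integrable in time, so the supports remain in a fixed compact set.

Let $X_\pm$ be the trajectories of $u$ with $X_\pm(t_0)=\bar X_\pm(t_0)$. They carry the densities $1\mp1$, and hence solve
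\[
 \partial_tX_\pm=-\nabla p(X_\pm)-(1\mp1)e_2.
\]
By Propositions~\ref{prop:approx}(v) and~\ref{prop:exact}, the curves $\bar X_\pm$ solve the same equations up to flat errors. The bound $\nabla^2p\geq-C_0t^{-1}I$ shows that $X_\pm-\bar X_\pm$ is flat.

All bounds are uniform in $t_0$. Along a sequence $t_0\downarrow0$, the solutions converge in every $H^k$, locally uniformly in $t\in(0,T_1]$, and the trajectories converge as well. The limit is a smooth solution $\rho$ of \eqref{eq:ipm} on $(0,T_1]$, even in $x$ and compactly supported. It has trajectories $X_\pm$ carrying the densities $0$ and $2$, with $X_\pm\to z_*$ and $|X_+-X_-|\lesssim t^m$. By Proposition~\ref{prop:approx}(vi), $\|u(t)\|_{L^\infty}\simeq\log(1/t)$ for small $t$.

Outside any neighborhood of $z_*$, all spatial derivatives of $\rho$ are bounded uniformly in $t$. The same then holds for $u$, and hence for $\partial_t\rho$. So $\rho(t)$ converges in $C^\infty_{\rm loc}(\D\setminus\{z_*\})$ as $t\downarrow0$. By Proposition~\ref{prop:approx}(iv), near $z_*$ the limit equals $1\mp1$ where $\pm(y-y_*)>C|x|$.

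Translate $z_*$ to the origin and apply \eqref{eq:reversal} with $T_1$ in place of $T$. The resulting solution has all the stated properties, with $\varrho=2T_1$.
\end{proof}

\appendix
\section{Multilinear and Cauchy integral estimates}\label{sec:appendix}

\subsection{The multilinear operators}

\begin{proof}[Proof of Lemma~\ref{lem:multi}]
Write $\alpha_*=1+|\alpha|$. For a perturbation $\psi$ and $j\geq1$, Sobolev embedding gives
\begin{gather*}
 \|\Delta_\alpha\psi\|_{L^2}\lesssim\alpha_*^{-1/4}\|\psi\|_{\X^1},\qquad
 \|\Delta_\alpha\psi\|_{L^\infty}\lesssim\alpha_*^{-3/4}\|\psi\|_{\X^2},\\
 \alpha_*\|\Delta_\alpha\partial^j\psi\|_{L^\infty}+\|\partial_\alpha\Delta_\alpha\partial^j\psi\|_{L^\infty}\lesssim\|\psi\|_{\X^{j+3}}.
\end{gather*}
The last left side is also bounded for a reference function. Part (i) follows from Minkowski's inequality, since $\|c\Delta_\alpha\phi\|_{H^k}\lesssim|\alpha|^{-1/4}\|\phi\|_{\X^k}$ for $|\alpha|\geq1$ and $\|\partial_\alpha(c\Delta_\alpha\phi)\|_{H^k}\lesssim\|\phi\|_{\X^{k+2}}$ for $|\alpha|\leq1$.

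\emph{The principal term.} Let $c$ be even, and put $c_0=c(x,0)$ and $\mathsf b=\frac1\pi\int c\,\alpha^{-1}d\alpha$. Integration by parts in $\alpha$ gives
\begin{equation}\label{eq:principal}
 \frac1\pi\int c\,\Delta_\alpha\psi_x\,d\alpha=\mathsf b\psi_x-c_0|D|\psi
 -\frac1\pi\int\partial_\alpha\Bigl(\frac{c-c_0}\alpha\Bigr)\bigl(\psi(x-\alpha)-\psi(x)\bigr)\,d\alpha.
\end{equation}
The last kernel is $O(\alpha_*^{-2})$. The last term is therefore bounded in $L^2$ by either $C\|\psi\|_{L^2}$ or $C\|\psi\|_{\dot H^{3/4}}$. The function $\partial_xc$ is $O(\alpha_*^{-1})$ and Lipschitz in $\alpha$, so $\mathsf b_x$ is bounded.

To bound $\mathsf b$, we may set the perturbations in $c$ to zero, since this changes $c$ by a Lipschitz function of size $O(\alpha_*^{-3/4})$. Let $L=1+|x|/W$. For $|\alpha|\leq L$, we have $|c(x,\alpha)-c(x,-\alpha)|\lesssim|\alpha|/L$. For an even function $Y$,
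\[
 \Delta_\alpha Y+\Delta_{-\alpha}Y=\frac{Y(\alpha+x)-Y(\alpha-x)}\alpha=O(|x|/|\alpha|).
\]
As $c$ is even, it follows that $|c(x,\alpha)-c(x,-\alpha)|\lesssim\min\{1,|x|/|\alpha|\}$. Together these bounds give $|\mathsf b|\lesssim\log W$.

\emph{The other terms.} If $|\gamma(x,\alpha)|\lesssim\alpha_*^{-3/4}$ and $\gamma$ is uniformly Lipschitz in $\alpha$, then
\begin{equation}\label{eq:hilbert}
 \Bigl\|\int\gamma\,\Delta_\alpha\psi\,d\alpha\Bigr\|_{L^2}\lesssim\|\psi\|_{L^2}.
\end{equation}
Indeed, $\gamma(x,0)\mathbf 1_{|\alpha|\leq1}$ contributes a truncated Hilbert transform, and the rest has an integrable kernel.

Expand $\partial_x^{j+1}(c\Delta_\alpha\phi)$ for $j\leq k$. Apart from $c\Delta_\alpha\partial^{j+1}\phi$, each term contains a factor $\Delta_\alpha\partial^{j_0}\phi$ with $j_0\leq j$, and at least one further difference quotient of a differentiated function. If no perturbation is differentiated, the $L^2$ norm of the term is $O(\alpha_*^{-5/4}\|\phi\|_{\X^1})$, which is integrable. Otherwise apply \eqref{eq:hilbert}, with $\psi$ the highest derivative of a perturbation that occurs. The other perturbations carry at most $\lfloor(k+1)/2\rfloor$ derivatives, and $\lfloor(k+1)/2\rfloor+3\leq\max\{k-1,7\}$. All these terms thus contribute at most $C\|\phi\|_{\X^k}$. With \eqref{eq:principal}, this proves (ii).

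For (iii), take $c=(1+(\Delta_\alpha F)^2)^{-1}$, and pair \eqref{eq:principal} with $\psi=\partial^k\phi$. Use
\[
 \psi|D|\psi=\frac12|D|(\psi^2)+\frac1{2\pi}\int(\Delta_\alpha\psi)^2\,d\alpha
\]
and the boundedness of $\mathsf b_x$ and $|D|c_0$. For (iv), expand
\[
 \partial_x^{k+1}\bigl(\arctan\Delta_\alpha(Y+\phi)-\arctan\Delta_\alpha Y\bigr).
\]
The principal term is the same as in (iii). By the fundamental theorem of calculus, every other term contains a factor formed from $\phi$. These terms are of the type just treated, and no derivative of $\phi$ in them has order above $k$. The highest one is estimated in $\X^k$ and the others in $\X^{\max\{k-1,7\}}$.
\end{proof}

\subsection{The velocity of a thin layer}

\begin{proof}[Proof of Lemma~\ref{lem:cauchy}]
The density is an average of sharp drops with respect to the probability measure $-\frac12r'(a')\,da'$. By the Biot--Savart law, $u_1-iu_2$ at $\zeta(x,a)$ is the corresponding average of
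\[
 I_{a,a'}(x)=\frac i\pi\oint\frac{\operatorname{Im}\zeta_x(x',a')\,dx'}{\zeta(x,a)-\zeta(x',a')}.
\]
On the torus there is an additional field with bounded derivatives, which satisfies all the required estimates. Let $I^\pm$ be the outer and inner limits of this integral for the single curve $\zeta(\cdot,0)$. The set $\{a'>a\}$ has measure $\frac12(1+r(a))$. It therefore suffices to bound $I^\pm$ and $I_{a,a'}-I^\pm$, where $\pm$ is the sign of $a-a'$. The passage to chart components is harmless, since the chart is the identity where $d$ is small.

Fix $x_0$ and put $d_0=d(x_0)$. Split the integrals by a smooth cutoff in $x'$, centered at $x_0$, whose width is a small multiple of $d_0$. We estimate derivatives at $x=x_0$.

\emph{The far part.} Differentiate with $x'$ fixed. For $j\geq1$, the $j$-th derivative of the integrand is $O(d_0^{1-j}|x-x'|^{-2})$. For $j=0$ it is $O(|x-x'|^{-1})$. This gives the bounds for $I^\pm$. In this region $d(x)+d(x')\lesssim|x-x'|$, and by hypothesis $|\partial_x^j(f-F)|\lesssim d^{2-j}$. The difference of the two integrands therefore gains a factor $|x-x'|$. Its integral is $O(1)$ for $j=0$, and $O(d_0^{1-j}(1+|\log d_0|))$ for $j\geq1$.

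\emph{The near part.} Rescale lengths by $d_0$. The curves are then bounded in $C^{k+4}$, up to translation, and differ by $O(d_0)$ in that norm. Let $\eta(x)$ be the rescaled value of $f(x,a)-f(x,a')$. It has a fixed sign, and $|\partial_x^j\eta|\lesssim|\eta|\lesssim d_0$. With $x'=x-\alpha$, the integral has the form
\[
 \int_{-c}^c\frac{\gamma(x,\alpha)\,d\alpha}{\alpha\,\mathsf p(x,\alpha)+\eta(x)\mathsf q(x)},
\]
where $\gamma,\mathsf p,\mathsf q$ are bounded in $C^{k+3}$. The vectors $\mathsf p$ and $\mathsf q$ are uniformly transversal, so the denominator has modulus comparable to $|\alpha|+|\eta|$.

Freeze $\gamma$ and $\mathsf p$ at $\alpha=0$. The frozen integral is an explicit difference of logarithms. It is a smooth function of $(\gamma,\mathsf p,\mathsf q,\eta)$ up to $\eta=0$ from either side. The remaining integrand is a quadratic form in $(\alpha,\eta)$ divided by the product of the two denominators. Because $|\partial_x^j\eta|\lesssim|\eta|$, its $x$ derivatives are again quotients of degree zero in $(\alpha,\eta)$ with bounded coefficients. They are thus bounded, and they change by $O(|\eta|/(|\alpha|+|\eta|))$ when $\eta$ is replaced by zero. Replacing $f(\cdot,a')$ by $F$ then changes them by $O(d_0)$. So the near part of $I^\pm$ is bounded in the rescaled $C^k$ norm, and that of the difference is $O(d_0(1+|\log d_0|))$. Undoing the scaling proves the estimates, since $d_0(1+|\log d_0|)\lesssim d_0^{1/2}$.

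The same splitting applies to $\V[\widehat F]$. The part $|x'|\geq4$ of \eqref{eq:V} is harmless because $\widehat F$ is bounded.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABC} L.~Alp\"oge, T.~Buckmaster, and M.~P. Coiculescu, \emph{Extending the C\'ordoba-Mart\'inez-Zoroa IPM blow-up to uniformly space-time smooth forcing}, arXiv:2609.16470, 2026.

\bibitem{CMZ} D.~C\'ordoba and L.~Mart\'inez-Zoroa, \emph{Finite time singularities of smooth solutions for the 2D incompressible porous media (IPM) equation with a smooth source}, arXiv:2410.22920v3, 2025.

\bibitem{Zheng} F.~Zheng, \emph{Finite-time blowup of the IPM equation from smooth initial data without forcing}, arXiv:2610.06544, 2026.

\bibitem{Dai} M.~Dai, \emph{Finite-time blowup for 2D unforced IPM}, arXiv:2610.06712, 2026.

\bibitem{Saffman} P.~G. Saffman, \emph{Exact solutions for the growth of fingers from a flat interface between two fluids in a porous medium or Hele-Shaw cell}, Quart. J. Mech. Appl. Math. \textbf{12} (1959), 146--150.

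\bibitem{JS} P.~Jacquard and P.~S\'eguier, \emph{Mouvement de deux fluides en contact dans un milieu poreux}, J. M\'ecanique \textbf{1} (1962), 367--394.

\bibitem{Merle} F.~Merle, \emph{Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity}, Comm. Math. Phys. \textbf{129} (1990), 223--240.

\bibitem{CGO} D.~C\'ordoba, F.~Gancedo, and R.~Orive, \emph{Analytical behavior of two-dimensional incompressible flow in porous media}, J. Math. Phys. \textbf{48} (2007), 065206.

\bibitem{KY} A.~Kiselev and Y.~Yao, \emph{Small scale formations in the incompressible porous media equation}, Arch. Ration. Mech. Anal. \textbf{247} (2023), Paper No.~1.

\bibitem{CPT} C.~Collot, C.~Prange, and J.~Tan, \emph{Stable self-similar singularity formation for infinite energy solutions of the incompressible porous medium equations}, Comm. Math. Phys. \textbf{407} (2026), Article~150.

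\bibitem{Dembski} K.~H. Dembski, \emph{Singularity formation in the incompressible porous medium equation without boundary mass}, arXiv:2511.01827, 2025.

\bibitem{ST} P.~G. Saffman and G.~I. Taylor, \emph{The penetration of a fluid into a porous medium or Hele-Shaw cell containing a more viscous liquid}, Proc. Roy. Soc. London Ser. A \textbf{245} (1958), 312--329.

\bibitem{GGNP} E.~Garc\'ia-Ju\'arez, J.~G\'omez-Serrano, H.~Q. Nguyen, and B.~Pausader, \emph{Self-similar solutions for the Muskat equation}, arXiv:2109.02565, 2021.

\bibitem{Otto} F.~Otto, \emph{Evolution of microstructure in unstable porous media flow: a relaxational approach}, Comm. Pure Appl. Math. \textbf{52} (1999), 873--915.

\bibitem{DR} J.~Duchon and R.~Robert, \emph{Linear wellposedness of the evolution equation of a mixing strip of two fluids with initially sharp interface in a porous medium}, Quart. Appl. Math. \textbf{61} (2003), 723--730.

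\bibitem{BCSW} R.~Bianchini, T.~Crin-Barat, L.-Y. Shou, and S.~Wang, \emph{Sharp asymptotic stability of the IPM equation in $\R^2$ via isopycnal coordinates}, arXiv:2611.06241, 2026.

\bibitem{CG} D.~C\'ordoba and F.~Gancedo, \emph{Contour dynamics of incompressible 3-D fluids in a porous medium with different densities}, Comm. Math. Phys. \textbf{273} (2007), 445--471.

\bibitem{Angenent} S.~B. Angenent, \emph{Nonlinear analytic semiflows}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{115} (1990), 91--107.

\bibitem{Calderon} A.~P. Calder\'on, \emph{Commutators of singular integral operators}, Proc. Natl. Acad. Sci. USA \textbf{53} (1965), 1092--1099.

\end{thebibliography}
\end{document}
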